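# The boundary of the Davis–Moussong complex is not an invariant of the group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each Coxeter generating set of a Coxeter group determines a CAT(0) space, the Davis–Moussong complex. Dranishnikov conjectured that the boundary of this space depends only on the group. We disprove the conjecture, using two generating sets that differ by a single twist. We also give a right-angled Coxeter group and a right-angled Artin group for which changing edge lengths in the standard cube complex produces a continuum of pairwise non-homeomorphic boundaries. Likewise, the boundary of Soergel's complex depends on the Dyer presentation. All the examples come from a graph product whose boundary, as a bare topological space, determines the asymptotic distances in one of its vertex groups.

## 1 Introduction

Coxeter groups and right-angled Artin groups come with preferred CAT(0) spaces: the Davis–Moussong complex [Dav08] and the universal cover of the Salvetti complex. Soergel [Soe22] united the two constructions in a complex $\Sigma$ on which any Dyer group acts geometrically. All these spaces are built from a presentation, and a group may have several presentations of the required form. How much of the geometry belongs to the group?

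The basic test is the visual boundary. It is an invariant for hyperbolic groups and for groups with isolated flats [HK05], and its shape is always an invariant [Bes96]. Croke and Kleiner [CK00] found a right-angled Artin group with two non-homeomorphic CAT(0) boundaries, and Wilson [Wil05] showed that this group has uncountably many. These examples are obtained by changing the angle between two commuting generators. Reflections prevent such a deformation: Qing [Qin16] showed that a geometric action of a right-angled Coxeter group on a Croke–Kleiner space forces right angles. Changing lengths can change the boundary as a space with a group action [CK02, Qin16], but this does not rule out non-equivariant homeomorphisms.

For Coxeter groups, the expected answer was Dranishnikov's Rigidity Conjecture [Dra01], which also appears in the problem list [Kap07].

**Conjecture.** *If $S$ and $S'$ are Coxeter generating sets of the same group $W$, then the Davis–Moussong complexes $\Sigma(W,S)$ and $\Sigma(W,S')$ have homeomorphic boundaries.*

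To our knowledge, no Coxeter group was known to have two non-homeomorphic CAT(0) boundaries of any kind. We show that the conjecture fails already for the elementary twists of [BMMN02]. These are the moves at the center of Fioravanti's solution of the isomorphism problem [Fio26].

**Theorem 1.1** (Theorem 5.3). *There is a Coxeter group $W$ with Coxeter generating sets $S$ and $S'$, related by one elementary twist and with all labels in $\{2,3,\infty\}$, such that $\partial\Sigma(W,S)$ and $\partial\Sigma(W,S')$ are not homeomorphic. For every $k$, there is a Coxeter group with $k$ Coxeter generating sets that give pairwise non-homeomorphic boundaries.*

Soergel's complex behaves in the same way, even for graph products.

**Theorem 1.2** (Theorem 5.4). *There is a graph product of finite cyclic groups with two Dyer graphs whose complexes $\Sigma$ have non-homeomorphic boundaries.*

In the right-angled case we can keep the complex and all its angles, and vary only a length.

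**Theorem 1.3** (Theorem 5.5). *There is a right-angled Coxeter group with the following property. Give length $t>0$ to the edges of its Davis–Moussong complex labeled by two specified generators, and length $1$ to the other edges. Then distinct values of $t$ give non-homeomorphic boundaries. The same holds for a right-angled Artin group and one specified generator. Both groups act geometrically on infinitely many CAT(0) cube complexes with pairwise non-homeomorphic boundaries.*

In each theorem the group can be taken one-ended. If we allow infinitely many ends, "not homeomorphic" can be improved to "not homotopy equivalent".

All three theorems follow from one rigidity statement. Let an infinite group $K$ act geometrically on a finite-dimensional CAT(0) space $C$, with a free orbit $Ko$, and put $|k|=d(o,ko)$. We make $K$ a vertex group of a graph product, which acts geometrically on a CAT(0) space $X(C)$.

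**Theorem 1.4** (Theorem 4.9). *If $\partial X(C)$ and $\partial X(C')$ are homeomorphic, then there is a bijection $\psi:K\to K'$ such that $|\psi(k)|/|k|\to1$ as $|k|\to\infty$.*

The proof builds on two earlier ideas. Bowers and Ruane [BR96] observed that an equivariant quasi-isometry between two products of a tree and a line need not extend to the boundaries; see [Yam09] for a Coxeter version. Kapovich and Kleiner [KK00] made the boundary of a hyperbolic group topologically rigid by amalgamating along a suitable pattern of subgroups. We amalgamate a product $Y\times\mathbb R$ along a pattern that forces every homeomorphism of boundaries to come from a bijection between orbits. The obstruction of Bowers and Ruane then applies to all homeomorphisms. As in [CK00] and [KK00], the first step is to recognize the vertex spaces of a splitting from the topology of the boundary.

Section 2 describes the spaces attached to graph products, and Section 3 recalls what we need about boundaries and dimension. In Section 4 we construct $X(C)$ and prove Theorem 1.4. The examples are given in Section 5.

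## 2 Graph products

**Definition 2.1.** A *model* of a nontrivial group $K$ is a proper CAT(0) space $C$ of finite covering dimension, together with a proper cocompact isometric action of $K$ and a base point $o$ with trivial stabilizer. We identify $K$ with the orbit $Ko$ and write $|k|=d(o,ko)$.

Let $\Delta$ be a finite simplicial graph with vertex set $V$. For each $v\in V$, let $G_v$ be a group with a model $C_v$. The graph product $G$ is the quotient of the free product of the $G_v$ in which the groups at adjacent vertices commute. For $J\subset V$, let $G_J$ be the subgroup generated by the $G_v$ with $v\in J$. By [Gre90], $G_J$ is the graph product over the full subgraph on $J$, and $G_J\cap G_{J'}=G_{J\cap J'}$. Writing $\operatorname{lk}(v)$ for the set of neighbors of $v$, we have
$$G=G_{V\setminus\{v\}}*_{G_{\operatorname{lk}(v)}}\big(G_v\times G_{\operatorname{lk}(v)}\big).\tag{2.1}$$

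**Definition 2.2.** For a clique $\sigma$ of $\Delta$, possibly empty, let $C_\sigma=\prod_{v\in\sigma}C_v$ with the $\ell^2$ metric. If $\sigma\subset\sigma'$, embed $C_\sigma$ in $C_{\sigma'}$ by using the base points as the remaining coordinates. Let $X$ be obtained from the spaces $G\times_{G_\sigma}C_\sigma$ by gluing along these embeddings, and give $X$ the length metric. We write $X_J$ for the same construction over $J\subset V$.

**Lemma 2.3.**

1. *$X$ is a model of $G$, and $\dim X\le\max_\sigma\sum_{v\in\sigma}\dim C_v$.*
2. *$X_J$ is a closed convex subspace of $X$. The intersection $gX_J\cap g'X_{J'}$ is empty if $gG_J\cap g'G_{J'}$ is empty. It equals $xX_{J\cap J'}$ if $x$ belongs to both cosets.*
3. *For each $v$, the space $X$ is glued from copies of $X_{V\setminus\{v\}}$ and $C_v\times X_{\operatorname{lk}(v)}$ along copies of $X_{\operatorname{lk}(v)}$, following the Bass–Serre tree of (2.1).*
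4. *Let $V=J\sqcup J'$. If every vertex of $J$ is adjacent to every vertex of $J'$, then $X=X_J\times X_{J'}$. If there is no edge between $J$ and $J'$, then $X$ is glued from copies of $X_J$ and $X_{J'}$ along points of $G$, following the Bass–Serre tree of $G_J*G_{J'}$. In this second case, each component of $X\setminus X_J$ has exactly one point of $X_J$ in its closure, and this point belongs to $G_J$.*

*Proof.* Every point of $X$ can be written as $[g,x]$, where $x\in C_\sigma$ has no coordinate in the orbit $G_v\subset C_v$. The point determines the coset $gG_\sigma$, and it lies in $g'X_J$ exactly when $gG_\sigma\subset g'G_J$. Thus $X_J$ injects into $X$, and the intersection formula follows. A clique either avoids $v$ or is contained in $\{v\}\cup\operatorname{lk}(v)$, which gives (3). Sorting the cliques in the same way gives (4).

For the metric statements we induct on $|V|$. The spaces glued in (3) are proper and CAT(0), and the copies of $X_{\operatorname{lk}(v)}$ in each of them form a locally finite family of closed convex subspaces. By successive applications of the gluing theorem [BH99, II.11.1], $X$ is CAT(0) and $X_{V\setminus\{v\}}$ is convex. Removing vertices one at a time shows that $X_J$ is convex.

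Distances between distinct points of $G_v\subset C_v$ are bounded below, so a ball meets only finitely many of the glued spaces. Hence $X$ is proper and the action is proper. The action is cocompact because $G_\sigma$ acts cocompactly on $C_\sigma$. The dimension bound follows from the product and sum theorems of dimension theory. ∎

**Example 2.4.** We normalize Davis–Moussong and Salvetti complexes so that all edges have length $1$.

Suppose that each $G_v$ is a Coxeter group and that $C_v$ is its Davis–Moussong complex for a generating set $S_v$, based at a vertex. Then $S=\bigsqcup_vS_v$ is a Coxeter generating set of $G$. The Coxeter polytope of a direct product is the product of the Coxeter polytopes, so $X=\Sigma(G,S)$.

Similarly, if the $C_v$ are universal covers of Salvetti complexes, then so is $X$.

Finally, for a graph product of finite cyclic groups, Soergel's complex $\Sigma$ [Soe22, Section 4.3] is the space of Definition 2.2 for the following models, after dividing its metric by $2$. The group $\mathbb Z/2$ acts on a unit segment, based at an endpoint. For $m\ge3$, the group $\mathbb Z/m$ acts on a star with $m$ arms of length $1/2$, based at a tip. If all the $C_v$ are complexes of this kind, then so is $X$.

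## 3 Boundaries

For a proper CAT(0) space $X$, we give $\overline X=X\cup\partial X$ the cone topology, which is compact and metrizable. We use the following standard facts [BH99, Chapter II.8].

**Fact 3.1.** Let $Y,Y'\subset X$ be closed and convex. Then $\partial Y$ is closed in $\partial X$, and the ray from a point of $Y$ to a point of $\partial Y$ stays in $Y$. Consequently, if $Y\cap Y'\ne\emptyset$, then $\partial Y\cap\partial Y'=\partial(Y\cap Y')$. If $Y$ and $Y'$ are at finite Hausdorff distance, then $\partial Y=\partial Y'$.

**Fact 3.2.** Suppose that $x_i\in X$ leaves every bounded set, and that the ray from the base point to $\xi_i\in\partial X$ passes within a uniformly bounded distance of $x_i$. Then $x_i\to\xi$ if and only if $\xi_i\to\xi$.

**Fact 3.3.** If $Y$ is unbounded, then $\partial(Y\times\mathbb R)$ is the suspension of $\partial Y$. It consists of two poles and the points $(\eta,s)$ with $\eta\in\partial Y$ and $s\in\mathbb R$. A sequence $(x_i,y_i)$ converges to $(\eta,s)$ if and only if $x_i\to\eta$ and $y_i/d(o,x_i)\to s$. We call $s$ the *slope*, and give the poles slopes $\pm\infty$.

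We also need two classical results on covering dimension [HW41, Eng78].

**Fact 3.4.** Let $Z$ be a compact metric space. Suppose that, for every $\varepsilon>0$, there is a continuous map from $Z$ to a compact metric space of dimension at most $d$ whose fibers have diameter less than $\varepsilon$. Then $\dim Z\le d$.

Applied to the radial retractions onto large balls, this gives $\dim\overline Y\le\dim Y$ for every proper CAT(0) space $Y$.

**Fact 3.5.** A closed $N$-dimensional ball cannot be disconnected by removing a closed subset of dimension at most $N-2$.

## 4 The space $X(C)$

### 4.1 Construction

Fix $n\ge1$. Let $K$ be an infinite group with a model $C$ of dimension at most $n$. The auxiliary vertex groups come in two types.

- In *Coxeter type*, the model $\mathbb R^k$ carries the standard action of $D_\infty^k$, with orbit $\mathbb Z^k$. A *connector* is $\mathbb Z/2$ acting on a unit segment.
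- In *Artin type*, the model $\mathbb R^k$ carries the standard action of $\mathbb Z^k$. A *connector* is $\mathbb Z$ acting on $\mathbb R$.

We fix one of the two types and define a graph $\Delta$ with twelve vertices.

**Definition 4.1.**

1. Let $B=\{a,c,z\}$, with edges $\{a,z\}$ and $\{c,z\}$. The vertex $c$ carries $K$ and $C$. The vertices $a$ and $z$ carry the model $\mathbb R$.
2. Add four isolated vertices $p,q_a,q_c,q_z$, with respective models
$$\mathbb R,\qquad\mathbb R^{n+3},\qquad\mathbb R^{n+5},\qquad\mathbb R^{n+7}.$$
Let $U=B\cup\{p,q_a,q_c,q_z\}$.
3. Add a vertex $w$ with model $\mathbb R^{n+9}$, adjacent to every vertex of $U$. Let $M=U\cup\{w\}$.
4. Put
$$J_0=B,\qquad J_v=(B\setminus\{v\})\cup\{p,q_v\}\quad(v\in B).$$
For each $j\in\{0,a,c,z\}$, add a connector vertex $\tau_j$, adjacent exactly to the vertices of $J_j$.

Let $\Delta^+$ be obtained from $\Delta$ by adding an isolated connector vertex $\tau_\emptyset$, and put $J_\emptyset=\emptyset$. We fix one of the graphs $\Delta$ and $\Delta^+$. We write $G=G(K)$ for the graph product and $X=X(C)$ for its model.

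The group $G(K)$ does not depend on $C$. Put $d=n+7$. By Lemma 2.3 and Fact 3.4, and because $\partial X_{J_v}$ contains the sphere $\partial C_{q_v}$, we have
$$
\begin{aligned}
\dim\partial X_{J_0}&\le n+1,&\qquad \dim\partial X_{J_a}&\in\{n+2,n+3\},\\
\dim\partial X_{J_c}&\in\{n+4,n+5\},&\qquad \dim\partial X_{J_z}&\in\{n+6,n+7\}.
\end{aligned}\tag{4.1}
$$
Moreover $\dim\overline{X_{J_j}}\le d$ for all $j$.

**Pieces, bands and walls.** A *piece* is a translate of $X_M=X_U\times\mathbb R^{d+2}$. The orbit cuts each connector model into unit intervals $I$. A *band* is a translate of a subspace $X_{J_j}\times I$ of $X_{J_j}\times C_{\tau_j}$. Its *wall* is the copy of $X_{J_j}$ over the midpoint of $I$.

No clique contains two connector vertices, so $X$ is the union of the pieces and the bands. Each band joins two pieces. By Lemma 2.3(3), each wall $H$ cuts $X$ into two closed convex halves $X^-$ and $X^+$ with intersection $H$. Thus the pieces and the bands are the vertices and the edges of a tree $\mathcal T$, and
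$$\partial X=\partial X^-\cup\partial X^+,\qquad \partial X^-\cap\partial X^+=\partial H.\tag{4.2}$$
Since bands are products, a ray that starts outside $H$ and meets $H$ does so at a single point, and crosses it there.

**Lemma 4.2.** *For the graph $\Delta$, the group $G$ is one-ended. For the graph $\Delta^+$, every homotopy equivalence $\partial X(C)\to\partial X(C')$ is a homeomorphism.*

*Proof.* Let the graph be $\Delta$, and let $G$ act on a tree with finite edge stabilizers. The group $G_M$ is a product of two finitely generated infinite groups, so it is one-ended and fixes a vertex. Each $G_{J_j}$ is infinite, so this is its only fixed vertex. As $G_{\tau_j}$ centralizes $G_{J_j}$, it fixes the same vertex. Hence $G$ has a fixed point, and $G$ is one-ended by Stallings' theorem.

Now let the graph be $\Delta^+$. In the tree $X_{\{p,\tau_\emptyset\}}$, choose a line $\ell$ through the base point that alternates between unit edges of the two kinds. The walls of type $\tau_\emptyset$ are points, so by (4.2) the boundaries of their halves are open and closed. Each end of $\ell$ is the intersection of a nested sequence of such sets. It is therefore a one-point component of $\partial X$.

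Given $\xi\in\partial X$, choose $x_i\in G$ converging to $\xi$. The line $x_i\ell$ crosses a one-point wall within distance $2$ on either side of $x_i$, and the base point lies beyond at most one of these two walls. So the ray from the base point to one of the ends of $x_i\ell$ passes within distance $2$ of $x_i$. By Fact 3.2, one-point components are dense in $\partial X$.

A self-map homotopic to the identity fixes every one-point component, so it is the identity. Apply this to the two composites of a homotopy equivalence with a homotopy inverse. ∎

### 4.2 Recognizing the pieces

**Definition 4.3.** A closed set $Z\subset\partial X$ is *solid* if $\dim Z>d$ and $Z\setminus A$ is connected for every closed set $A\subset\partial X$ with $\dim A\le d$.

This notion depends only on the topology of $\partial X$.

**Lemma 4.4.** *The maximal solid subsets of $\partial X$ are exactly the boundaries of the pieces.*

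*Proof.* The space $\partial X_M$ is the join of the nonempty space $\partial X_U$ with the sphere $S^{d+1}$. It is therefore a union of closed $(d+2)$-balls, all containing this sphere. After removing a closed set of dimension at most $d$, each ball remains connected by Fact 3.5, and some point of the sphere remains. So the boundary of each piece is solid.

By (4.2), the boundaries of two distinct pieces meet in a set of dimension at most $d$, so neither contains the other. It remains to show that every solid set $Z$ lies in the boundary of a piece.

Let $H$ be a wall. The set $Z\setminus\partial H$ is connected and nonempty. By (4.2), $Z$ is contained in exactly one of $\partial X^-$ and $\partial X^+$. Orient the corresponding edge of $\mathcal T$ toward that half.

No vertex has two outgoing edges, since otherwise $Z$ would lie in the boundaries of both halves of one of the two walls. Following outgoing edges, we therefore either reach a vertex with no outgoing edge or obtain an infinite oriented ray in $\mathcal T$.

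In the first case, choose a point in the corresponding piece. The ray from this point to a point of $Z$ crosses no adjacent wall, by Fact 3.1. It stays within distance $1/2$ of the piece. Thus $Z$ lies in the boundary of the piece.

We now exclude the second case. Let $H_1,H_2,\dots$ be the walls along the oriented ray, and let $x$ be a point of its initial piece. Label the halves so that $x\in X_i^-$ and $Z\subset\partial X_i^+$. For $\zeta\in Z$, let $\gamma_\zeta$ be the ray from $x$ to $\zeta$.

If $\zeta\in\partial H_i$, then $\gamma_\zeta$ stays in $X_i^-$, so it does not meet $H_i$. If $\zeta\notin\partial H_i$, then $\gamma_\zeta$ cannot stay in $X_i^-$, so it crosses $H_i$ at a single point. Define
$$\pi_i:Z\longrightarrow\overline{H_i}$$
by $\pi_i(\zeta)=\zeta$ in the first situation, and by the crossing point in the second.

We check that $\pi_i$ is continuous. Let $\zeta_m\to\zeta$, so that $\gamma_{\zeta_m}\to\gamma_\zeta$ uniformly on compact sets.

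- If $\zeta\notin\partial H_i$, then for large $m$ the rays $\gamma_{\zeta_m}$ cross $H_i$ within a bounded time. Every limit of their crossing points lies in $\gamma_\zeta\cap H_i=\{\pi_i(\zeta)\}$.
- If $\zeta\in\partial H_i$, then the crossing points that exist leave every bounded set, since $\gamma_\zeta$ misses $H_i$. Hence $\pi_i(\zeta_m)\to\zeta$ by Fact 3.2.

Two points with the same image under $\pi_i$ have rays that agree at least until time $d(x,H_i)$, which tends to infinity with $i$. Thus the diameters of the fibers of $\pi_i$ tend uniformly to zero. Since $\dim\overline{H_i}\le d$, Fact 3.4 gives $\dim Z\le d$, a contradiction. ∎

### 4.3 Recognizing the group elements

For $j\in\{0,a,c,z\}$, a *trace of type $j$* is a set $\partial(gX_{J_j})$ with $g\in G_U$. All traces lie in $\partial X_U\subset\partial X_M$.

We first record how subspaces of $X_U$ meet at infinity. Let $F$ be one of the components $B,\{p\},\{q_a\},\{q_c\},\{q_z\}$ of $U$. For $J\subset U$ and $g,x\in G_U$, we have
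$$
\partial(gX_J)\cap\partial(xX_F)=
\begin{cases}
\emptyset&\text{if }gG_J\cap xG_F=\emptyset,\\
\partial(yX_{J\cap F})&\text{if }y\in gG_J\cap xG_F.
\end{cases}\tag{4.3}
$$
In the first case, Lemma 2.3(2) and (4) show that a single point separates the two subspaces in $X_U$, so they contain no asymptotic rays. The second case follows from Lemma 2.3(2) and Fact 3.1.

**Lemma 4.5.** *A trace determines its type $j$ and its coset $gG_{J_j}$. The traces are exactly the maximal sets among the intersections $\partial X_M\cap\partial P$, where $P$ ranges over the pieces other than $X_M$.*

*Proof.* We first show that a trace is not contained in the trace of a different coset.

For $v\in B$, the trace $\partial(gX_{J_v})$ contains the sphere $\partial(gC_{q_v})$. By (4.3), any trace meeting this sphere has type $v$, and its coset meets $gG_{q_v}$. That coset is therefore $gG_{J_v}$.

Traces of type $0$ with different cosets are disjoint, again by (4.3). The intersection of $\partial(gX_B)$ with a trace of type $v\in B$ is either empty or of the form $\partial(yX_{B\setminus\{v\}})$, with $y\in gG_B$. It then misses the nonempty subset $\partial(yC_v)$ of $\partial(gX_B)$. So $\partial(gX_B)$ is not contained in a trace of type $v$.

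The bands adjacent to $X_M$ are attached along the subspaces $gX_{J_j}$ with $g\in G_M=G_U\times G_w$. The $G_w$-coordinate of $g$ only moves such a subspace to a parallel copy. Thus the boundaries of the corresponding walls are exactly the traces, together with the empty set when $\tau_\emptyset$ is present.

By (4.2), $\partial X_M\cap\partial P$ is contained in the boundary of the first wall between $X_M$ and $P$. Equality holds when $P$ is adjacent to $X_M$. The lemma follows. ∎

For $g\in G_B$ and $v\in B$, put $T_v(g)=\partial(gX_{J_v})$. Since $\partial X_{B\setminus\{v\}}\ne\emptyset$, formula (4.3) shows that these are exactly the traces of type $v$ that meet $\partial X_B$. By Lemma 4.5,
$$T_v(g)=T_v(g')\iff g^{-1}g'\in G_{B\setminus\{v\}}.\tag{4.4}$$

**Lemma 4.6.** *Let $g_a,g_c,g_z\in G_B$, and put*
$$Z=\big(T_a(g_a)\cap T_c(g_c)\cap T_z(g_z)\big)\setminus\partial X_B.$$
*Then $Z$ is nonempty if and only if there is $g\in G_B$ with $T_v(g_v)=T_v(g)$ for all $v\in B$. This element is unique, and every ray from a point of $X_B$ to a point of $Z$ passes through it.*

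*Proof.* Uniqueness follows from (4.4), since the three groups $G_{B\setminus\{v\}}$ have trivial intersection. If $g$ exists, then $Z$ contains $\partial(gC_p)$, by (4.3) and because $p$ belongs to $J_a$, $J_c$ and $J_z$.

Conversely, let $\xi\in Z$. Every ray from a point of $X_B$ to $\xi$ stays in $X_U$ and eventually leaves $X_B$. These rays are asymptotic, so by Lemma 2.3(4) they enter the same component of $X_U\setminus X_B$. Hence they all pass through the same point $g\in G_B$.

The ray from $g_v$ to $\xi$ lies in $g_vX_{J_v}$. Therefore $g\in g_vG_{J_v}$, and $T_v(g)=T_v(g_v)$. ∎

We denote the set $Z$ associated with $g$ by $Z_g$.

Now let $C'$ be a model of an infinite group $K'$, also of dimension at most $n$. We use the same type and the same graph, and mark the corresponding objects with a prime.

**Proposition 4.7.** *Let $h:\partial X\to\partial X'$ be a homeomorphism. After composing $h$ with an element of $G'$, there is a bijection $\varphi:G_B\to G'_B$ such that:*

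1. *$\varphi(1)=1$, and $\varphi(gG_J)=\varphi(g)G'_J$ for all $g\in G_B$ and $J\subset B$;*
2. *if a sequence $x_i\in G_B$ converges to $\xi\in\partial X_B$, then $\varphi(x_i)$ converges to $h(\xi)$.*

*Proof.* By Lemma 4.4, $h$ induces a bijection between the boundaries of pieces. After translating, we may assume $h(\partial X_M)=\partial X'_M$. By Lemma 4.5, $h$ then induces a bijection between traces, and by (4.1) it preserves their types. Translating by an element of $G'_U$, we may also assume $h(\partial X_B)=\partial X'_B$.

Thus, for each $v\in B$, the map $h$ sends the family of sets $T_v(g)$ bijectively to the family of sets $T'_v(g')$. Apply Lemma 4.6 to $h$ and to $h^{-1}$. We obtain a bijection $\varphi:G_B\to G'_B$ such that
$$h(T_v(g))=T'_v(\varphi(g)),\qquad h(Z_g)=Z'_{\varphi(g)}.$$
A last translation, by an element of $G'_B$, arranges $\varphi(1)=1$.

By (4.4), assertion (1) holds for $J=B\setminus\{v\}$. The other cases follow by taking intersections.

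For (2), choose $\xi_i\in Z_{x_i}$. The ray from the base point to $\xi_i$ passes through $x_i$, so $\xi_i\to\xi$ by Fact 3.2. Hence $h(\xi_i)\to h(\xi)$. The ray from the base point to $h(\xi_i)$ passes through $\varphi(x_i)$. These points leave every bounded set, since $\varphi$ is injective and bounded sets contain finitely many group elements. A second application of Fact 3.2 gives $\varphi(x_i)\to h(\xi)$. ∎

### 4.4 Recognizing lengths

Put $L=G_{\{a,c\}}$ and $Y=X_{\{a,c\}}$. Then $X_B=Y\times\mathbb R$, and the orbit $G_B$ is the subset $L\times\mathbb Z$. By Proposition 4.7(1), the bijection $\varphi$ has the form
$$\varphi(g,y)=(\varphi_1(g),\varphi_2(y)).$$
Here $\varphi_1:L\to L'$ and $\varphi_2:\mathbb Z\to\mathbb Z$ are bijections that preserve the base points. Moreover, $\varphi_1$ sends cosets of $G_a$ onto cosets of $G'_a$, and sends $K$ onto $K'$.

**Proposition 4.8.** *We have $|\varphi_1(g)|/|g|\to1$ as $|g|\to\infty$ in $L$.*

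*Proof.* We use the coordinates of Fact 3.3, and apply Proposition 4.7(2) throughout.

The points $(1,y)$ converge to the two poles as $y\to\pm\infty$. Their images lie on a vertical line, so $h$ sends poles to poles. After reversing the coordinate on $\mathbb R$ in $X'_B$ if necessary, we have $\varphi_2(y)\to\pm\infty$ as $y\to\pm\infty$. Thus $\varphi_2$ restricts to a bijection between two cofinite subsets of $\mathbb N$.

Similarly, if $g_i\to\eta\in\partial Y$, then the points $(\varphi_1(g_i),0)$ converge to $h(\eta,0)$. So $h(\eta,0)=(\eta',0)$ for some $\eta'\in\partial Y'$, and $\varphi_1(g_i)\to\eta'$.

Every point $(\eta,s)$ with $s>0$ is a limit of points $(g_i,y_i)\in L\times\mathbb Z$ with $g_i\to\eta$ and $y_i\to+\infty$. It follows that $h$ maps the arc $\{\eta\}\times[0,\infty]$ into $\{\eta'\}\times[0,\infty]$. This map is continuous and injective, and it preserves both endpoints. Therefore
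$$h(\eta,s)=(\eta',f_\eta(s)),$$
where $f_\eta$ is an increasing homeomorphism of $[0,\infty]$. In particular, for $s\in[0,\infty)$,
$$g_i\to\eta\ \text{ and }\ \frac{y_i}{|g_i|}\to s
\quad\Longrightarrow\quad
\frac{\varphi_2(y_i)}{|\varphi_1(g_i)|}\to f_\eta(s).\tag{4.5}$$

**Claim 1.** *We have $\varphi_2(r)/r\to1$ as $r\to+\infty$.*

First let $y_i\le y'_i$ be integers tending to $+\infty$. We show that
$$\limsup_i\frac{\varphi_2(y_i)}{\varphi_2(y'_i)}\le1.\tag{4.6}$$
Passing to subsequences, we may suppose that $y_i/y'_i\to s\le1$. Choose $g_i\in G_a$ with $|g_i|=y'_i$, converging to an end $\eta$ of the line $C_a$. By (4.5), the ratio in (4.6) tends to $f_\eta(s)/f_\eta(1)\le1$.

Since $\varphi_2$ is a bijection between cofinite subsets of $\mathbb N$, the pigeonhole principle gives a constant $b$ with the following property. For every large $r$, there are positive integers $y^-\le r\le y^+$ such that
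$$\varphi_2(y^-)\ge r-b,\qquad\varphi_2(y^+)\le r+b.$$
Both $y^-$ and $y^+$ tend to infinity with $r$. Applying (4.6) to the pairs $(y^-,r)$ and $(r,y^+)$ gives
$$(1-o(1))(r-b)\le\varphi_2(r)\le(1+o(1))(r+b).$$
This proves Claim 1.

Put $\kappa(\eta)=1/f_\eta(1)$. This is a continuous positive function on $\partial Y$, because $h$ is continuous. Taking $y_i=\lfloor|g_i|\rfloor$ in (4.5) and using Claim 1, we obtain
$$g_i\to\eta\quad\Longrightarrow\quad\frac{|\varphi_1(g_i)|}{|g_i|}\to\kappa(\eta).\tag{4.7}$$

**Claim 2.** *The function $\kappa$ is identically $1$.*

Let $\eta$ be an end of a line $uC_a$, with $u\in L$. The map $\varphi_1$ sends the integer points of this line bijectively to those of the line $\varphi_1(u)C'_a$. Since $h$ is injective, the two ends go to the two distinct ends. So $\varphi_1$ restricts to a bijection between cofinite subsets of the integer points of two half-lines, the first of which converges to $\eta$.

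On each half-line, the distance to the base point differs from the position along the half-line by a bounded amount. By (4.7), we thus have a bijection $\theta$ between cofinite subsets of $\mathbb N$ with $\theta(m)/m\to\kappa(\eta)$. Counting the integers in a long initial interval gives $\kappa(\eta)=1$.

The ends of these lines are dense in $\partial Y$. Indeed, given $\xi\in\partial Y$, choose $u_i\in L$ converging to $\xi$. By Lemma 2.3(4), all geodesics from the base point to the line $u_iC_a$ enter it at the same point. So the ray to one of its ends passes through $u_i$, and these ends converge to $\xi$ by Fact 3.2. Continuity of $\kappa$ proves Claim 2.

The proposition now follows from (4.7) and the compactness of $\overline Y$. ∎

**Theorem 4.9.** *Let $C$ and $C'$ be models, of dimension at most $n$, of infinite groups $K$ and $K'$. Suppose that $\partial X(C)$ and $\partial X(C')$ are homeomorphic. Then there is a bijection $\psi:K\to K'$ such that $|\psi(k)|/|k|\to1$ as $|k|\to\infty$. For the graph $\Delta^+$, it suffices to assume that the boundaries are homotopy equivalent.*

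*Proof.* Let $\psi$ be the restriction of $\varphi_1$ to $K$. Since $C$ is convex in $Y$ and $C'$ is convex in $Y'$, lengths can be measured in $C$ and $C'$. Now apply Proposition 4.8. The last assertion follows from Lemma 4.2. ∎

## 5 The Davis–Moussong, Dyer and Salvetti complexes

The *distance spectrum* of a model $C$ of $K$ is the multiset $\{|k|:k\in K\}$. It is encoded by the series
$$F_C(s)=\sum_{k\in K}e^{-s|k|},$$
which converges for large $s$. For infinite $K$, the *entropy* of $C$ is the abscissa of convergence of this series. A bijection as in Theorem 4.9 preserves this abscissa, so we have the following.

**Corollary 5.1.** *The homeomorphism type of $\partial X(C)$ determines the entropy of $C$. For the graph $\Delta^+$, so does its homotopy type.*

Any difference between distance spectra can be turned into a difference of entropies. Let $C^{(m)}$ be the model of the free product of $K$ with $m$ copies of $\mathbb Z/2$ given by Definition 2.2, using unit segments for the new factors. Its dimension is $\max(\dim C,1)$.

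**Lemma 5.2.** *Let $C_1,\dots,C_k$ be models with pairwise distinct distance spectra. For all large $m$, the models $C_1^{(m)},\dots,C_k^{(m)}$ have pairwise distinct entropies.*

*Proof.* By Lemma 2.3(4), the length of an element of a free product is the sum of the lengths of its syllables. For each factor, let $x_j$ be the sum of $e^{-s|g|}$ over its nontrivial elements. The series of the free product is then the sum of the monomials $x_{j_1}\cdots x_{j_r}$ in which consecutive indices are distinct.

Suppose that the $x_j$ are finite, and put $y_j=x_j/(1+x_j)$, so that $x_j=y_j+y_j^2+\cdots$. The series becomes $\sum_{r\ge0}(\sum_jy_j)^r$, which converges exactly when $\sum_jy_j<1$. For $C^{(m)}$, this condition reads
$$mF_C(s)<1+e^s.$$

If two spectra differ, the smallest length with different multiplicities dominates the difference of their series as $s\to\infty$. So there is $s_0>0$ such that the values $F_{C_i}(s)$ are finite and pairwise distinct for all $s\ge s_0$.

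Take $m>1+e^{s_0}$. Since $F_{C_i}\ge1$ and $F_{C_i}$ is decreasing, the entropy of $C_i^{(m)}$ is the unique solution $s>s_0$ of $mF_{C_i}(s)=1+e^s$. These solutions are pairwise distinct. ∎

In the next three theorems, the graph $\Delta$ gives a one-ended group. The graph $\Delta^+$ gives boundaries that are not even homotopy equivalent.

**Theorem 5.3.**

1. *There is a Coxeter group $W$ with Coxeter generating sets $S$ and $S'$, related by one elementary twist and with labels in $\{2,3,\infty\}$, such that $\partial\Sigma(W,S)$ and $\partial\Sigma(W,S')$ are not homeomorphic.*
2. *For every $k$, there is a Coxeter group with $k$ Coxeter generating sets whose Davis–Moussong complexes have pairwise non-homeomorphic boundaries.*

*Proof.* Suppose that a Coxeter group $K_0$ has generating sets whose Davis–Moussong complexes $C_i$ have pairwise distinct distance spectra. Choose $m$ as in Lemma 5.2. Let $K$ be the free product of $K_0$ with $m$ copies of $\mathbb Z/2$, and let $n$ bound the dimensions of the $C_i$.

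In Coxeter type, the spaces $X(C_i^{(m)})$ are Davis–Moussong complexes of the single group $W=G(K)$, by Example 2.4. By Corollary 5.1, their boundaries are pairwise non-homeomorphic. It remains to find suitable groups $K_0$.

For (2), recall that the dihedral group of order $12$ is a Coxeter group both of type $I_2(6)$ and of type $I_2(3)\times A_1$. The corresponding Coxeter polytopes are a regular $12$-gon and a hexagonal prism. In the first there are two elements at distance $1$ from the identity, and in the second there are three.

Let $K_0$ be the free product of $k$ copies of this group, and use the prism for $i$ of the factors. Exactly $2k+i$ elements then have length $1$. Thus the spectra for $i=1,\dots,k$ are distinct.

For (1), let
$$K_0=\langle s,t,x,y\mid s^2=t^2=x^2=y^2=(st)^3=(sx)^2=(sy)^2=1\rangle.$$
Conjugation by $sts$ exchanges $s$ and $t$. Replacing $y$ by $y'=(sts)\,y\,(sts)$ is an elementary twist [BMMN02]. It gives a Coxeter generating set $\{s,t,x,y'\}$ whose finite labels are
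$$m(s,t)=3,\qquad m(s,x)=m(t,y')=2.$$
This replacement is also an elementary twist in $W$. Indeed, each generator outside $K_0$ that has a finite label with $y$ commutes with both $s$ and $t$.

Let $C_1$ and $C_2$ be the complexes before and after the twist. In $C_1$, the subgroup $\langle s\rangle\times\langle x,y\rangle$ spans a convex flat strip of width $1$. So $|sxy|=\sqrt5$. We show that $\sqrt5$ does not belong to the spectrum of $C_2$.

The complex $C_2$ is a surface with boundary, made of regular hexagons and squares. Each side of a hexagon is glued to a square. Each square is glued to hexagons along two opposite sides, and its other two sides lie in the boundary.

Consider a geodesic $\gamma$ between two vertices, with no vertex in its interior. If $\gamma$ lies in one polygon, its length is $1$, $\sqrt2$, $\sqrt3$ or $2$. Otherwise, $\gamma$ meets the interior of at least one square. In each such square it runs between the two glued sides, and so has length at least $1$ there. We claim that the total length of $\gamma$ then exceeds $\sqrt5$.

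*Three or more squares.* The length is at least $3$.

*Two squares.* The geodesic crosses a hexagon between the squares. If it does so between non-adjacent sides, its total length is again at least $3$. Suppose that it crosses between two sides meeting at a vertex. Seen from that vertex, $\gamma$ sweeps an angle of at least $\pi/4$ in each square and an angle of $2\pi/3$ in the hexagon. The sum exceeds $\pi$, which is impossible for a straight segment.

*One square.* If $\gamma$ enters both neighboring hexagons, it extends at least $\sqrt3/2$ into each of them, so its length is at least $1+\sqrt3$. Otherwise, develop the square as $[-1,0]\times[0,1]$, with the hexagon on the right. By symmetry, we may assume that $\gamma$ starts at $(-1,0)$. It crosses the interior of the common side, so it ends at $(\sqrt3/2,3/2)$ or at $(\sqrt3,1)$. The squared lengths are $4+\sqrt3$ and $5+2\sqrt3$, both greater than $5$.

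This proves the claim. Every geodesic between vertices is a concatenation of geodesics of the kind just considered. A concatenation of two or more has length $2$ or length at least $1+\sqrt2>\sqrt5$. Thus $\sqrt5$ does not occur, and the spectra of $C_1$ and $C_2$ differ. ∎

**Theorem 5.4.** *There is a graph product of finite cyclic groups with two Dyer graphs whose complexes $\Sigma$ have non-homeomorphic boundaries.*

*Proof.* The group $\mathbb Z/6\cong\mathbb Z/2\times\mathbb Z/3$ has a Dyer graph with one vertex and a Dyer graph with two adjacent vertices. For the first, the model in Example 2.4 is a star, and five elements have length $1$. For the second, it is the product of a segment and a tripod, and three elements have length $1$.

Apply Lemma 5.2 and Corollary 5.1 in Coxeter type. By Example 2.4, the two resulting spaces are Soergel's complexes for two Dyer graphs of the same group. ∎

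**Theorem 5.5.** *There are a right-angled Coxeter group and a right-angled Artin group that each act geometrically on a family of CAT(0) spaces $X_t$, $t>0$, with pairwise non-homeomorphic boundaries. The space $X_t$ is the standard cube complex in which the edges labeled by two specified generators, respectively one specified generator, have length $t$. For integral $t$, it is isometric to a CAT(0) cube complex with unit cubes on which the group acts geometrically.*

*Proof.* Take $K=D_\infty$ in Coxeter type and $K=\mathbb Z$ in Artin type. Let $C_t$ be the real line with orbit $t\mathbb Z$, and put $X_t=X(C_t)$. By Example 2.4, this is the space described in the statement.

In $C_t$, the number of elements of length at most $r$ is $2r/t+O(1)$. A bijection as in Theorem 4.9 between the orbits in $C_t$ and $C_{t'}$ therefore forces $t=t'$. For integral $t$, subdivide each edge of length $t$ into unit edges, and subdivide the cubes accordingly. ∎

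**Remark 5.6.** Theorem 5.5 shows that subdividing a cocompact CAT(0) cube complex along one orbit of hyperplanes can change the homeomorphism type of its boundary. More generally, the proof of Theorem 5.3 applies to any two Coxeter generating sets with different distance spectra. After enlarging the group, the boundary detects the difference.

**Remark 5.7.** Our proof uses the auxiliary vertices in an essential way, and does not decide whether changing lengths alters the boundary of the original Croke–Kleiner complex. It also leaves open Bestvina's question [Bes96] of whether all CAT(0) boundaries of a group are cell-like equivalent. Is this true at least for the boundaries of the Davis–Moussong complexes of a fixed Coxeter group?
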